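\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\U}{\mathrm U}
\newcommand{\RO}{\mathrm O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\CR}{\mathcal R}
\newcommand{\CK}{\mathcal K}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CZ}{\mathcal Z}
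\newcommand{\V}{\mathbb V}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\GG}{G\sigma/\!\!/G}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Quantum symmetric subgroups at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A symmetric subgroup $K$ of a simply connected semisimple group has two quantizations. One comes from the quantum symmetric pair, and the other from the quantum group of $K$. We prove that they are isomorphic as coalgebras near every root of unity whose order is odd, very good, and greater than twice the Coxeter number of $K$. The corresponding small quantum groups are isomorphic as algebras. For all Satake diagrams this gives the classification of simple modules at such roots of unity, a highest weight structure, Lusztig's character formula, and the cohomology ring of the small $\imath$quantum group.
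\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum groups at roots of unity}
Lusztig's integral form of a quantum group can be specialized at a root of unity \cite{Lu90}. The resulting representation theory is close to that of a Chevalley group in positive characteristic, and its main questions have been answered. The modules form a highest weight category. The simple characters are given by affine Kazhdan--Lusztig polynomials \cite{KL,KT,ABG}. The cohomology of the small quantum group is the coordinate ring of the nilpotent cone \cite{GK}. The proofs all begin with the triangular decomposition.

\subsection{Two quantizations of a symmetric subgroup}
Let $G$ be a simply connected semisimple complex group with an involution $\theta$, and let $K=G^\theta$. Write $\fg\supset\fk$ for the Lie algebras and $(\U,\U^\imath)$ for Letzter's quantum symmetric pair \cite{Le99}. Song \cite{So25} constructed a model of $K\subset G$ over $\BZ$ together with a quantization. The \emph{quantum symmetric subgroup} is the coalgebra $\RO^\imath$ obtained by restricting the integral quantized coordinate ring $\RO(G)$ to $\U^\imath$.

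The reductive group $K$ also has its own quantum group $\U^\fk$ and quantized coordinate ring $\RO(K)$. As explained in \cite[\S3.5]{So25}, one cannot expect $\RO(K)$ to be a Hopf quotient of $\RO(G)$. On the other hand, $\U^\imath$ has no triangular decomposition, so the usual methods do not apply to $\RO^\imath$. Developing its representation theory at roots of unity is one of the problems in Wang's survey \cite{Wang}.

\subsection{Main results}
Let $h$ be the largest Coxeter number of a simple factor of $\fk$, with $h=1$ if $\fk$ is abelian. Let $\zeta\in\BC$ be a root of unity of order $\ell$. We assume:
\begin{equation}\label{eq:ell}
\text{$\ell$ is odd, $\ell>2h$, and every prime factor of $\ell$ is very good for $\fg$ and for $[\fk,\fk]$.}
\end{equation}
A prime is very good if it is good and does not divide the index of connection. Put $R=\BC[[\hbar]]$ and $q=\zeta e^{\hbar}$. Let $\fu^\imath$ and $\fu^\fk$ be the small $\imath$quantum group and the small quantum group of $K$. They are quotients of the De Concini--Kac forms of $\U^\imath$ and $\U^\fk$ over $R$. Let $\widehat\U^\imath$ and $\widehat\U^\fk$ be the completions of these forms along the two kernels. For a dominant weight $\lambda\in X^+$ of $K$, let $M_\lambda$ be the simple $\U^\imath$-module at generic $q$ that deforms the simple $K$-module of highest weight $\lambda$ (Proposition~\ref{prop:generic}).

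\begin{thmintro}[Theorem~\ref{thm:iso} \& Theorem~\ref{thm:coalg}]\label{thm:1}
Assume \eqref{eq:ell}.
\begin{enumerate}
\item There is an $R$-algebra isomorphism $\widehat\U^\imath\cong\widehat\U^\fk$ under which $M_\lambda$ corresponds to the simple module of highest weight $\lambda$.
\item It induces an isomorphism of augmented algebras $\fu^\imath\cong\fu^\fk$.
\item It induces an isomorphism of $R$-coalgebras $\RO^\imath_R\cong\RO_R(K)$.
\end{enumerate}
\end{thmintro}

Thus $\RO_R(K)$ is a quotient of $\RO_R(G)$ after all, as a coalgebra. We obtain the following description of the representations.

\begin{thmintro}[Section~\ref{sec:reps}]\label{thm:2}
Assume \eqref{eq:ell}.
\begin{enumerate}
\item The finite-dimensional $\RO^\imath_\zeta$-comodules form a highest weight category, with simple objects $L(\lambda)$ for $\lambda\in X^+$. The standard object $\Delta(\lambda)$ is the reduction of a lattice in $M_\lambda$.
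\item Let $\lambda+\rho$ lie in the antidominant $\ell$-alcove of $K$, and let $w$ be an element of the affine Weyl group of $K$ with $w\cdot\lambda\in X^+$ (dot action). Then
\[
[L(w\cdot\lambda)]=\sum_{y\le w,\ y\cdot\lambda\in X^+}(-1)^{l(w)-l(y)}P_{y,w}(1)\,[\Delta(y\cdot\lambda)].
\]
\item The algebra $\fu^\imath$ has $\ell^{\operatorname{rank}K}$ simple modules, with the same dimensions and extension groups as those of $\fu^\fk$.
\item We have $H^{\mathrm{odd}}(\fu^\imath,\BC)=0$, and $H^{2\bullet}(\fu^\imath,\BC)$ is the graded coordinate ring of the nilpotent cone of $\fk$.
\end{enumerate}
\end{thmintro}

Oddness of $\ell$ cannot be dropped (Remark~\ref{rem:even}). The other conditions in \eqref{eq:ell} are used in the proof, and we do not know whether they are necessary.

\subsection{The method}
We show that a short list of properties determines both completed algebras. The properties concern the centre and the functors of tensoring with $\U$-modules. For $\U^\imath$ we derive them from the universal $K$-matrix. They force the most singular block to be a matrix algebra over the completed enveloping algebra of $\fk$. Modulo $\hbar$, every other block is the endomorphism ring of a vector bundle on a finite cover of the regular locus of $\fk^*$. Translation functors are given there by line bundles, and the deformation in $\hbar$ tells us which ones. This determines the vector bundles. They are rigid, so the result lifts to $R$.

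\subsection{Historical remarks}
Bao and Sale \cite{BSa} constructed the Frobenius morphism for quantum symmetric pairs. Bao and Song \cite{BS22} split it in quasi-split types. Song and Zhang \cite{SZ} determined the centre and the degree of the De Concini--Kac form of $\U^\imath$; see also \cite{SZb} for symmetric spaces. Their preprint \cite{SZ} is the closest earlier work, and we depend on it through Theorem~\ref{thm:SZ}. Theorem~\ref{thm:2}(4) answers the question on cohomology raised in \cite[\S1.8]{SZ}. For generic $q$, integrable modules are studied in \cite{Wa}, and the comparison of $\U^\imath$ with $U(\fk)$ near $q=1$ in \cite{DNTY}.

Several ideas in the proof come from other settings. The Azumaya property of the most singular block is due to Brown and Gordon \cite{BG} for enveloping algebras and quantum groups. Splitting bundles and their behaviour under translation come from \cite{BMR,BM}, and the study of wall-crossing on the regular locus from \cite{BR}. Recovering a category from its behaviour in small codimension goes back to \cite{Soe,AJS}. The maximality argument in Proposition~\ref{prop:regular} is standard for noncommutative crepant resolutions \cite{IW}.

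\section{Preliminaries}

\subsection{Symmetric subgroups}\label{sec:sym}
All our objects are compatible with products, so we assume that the Satake diagram $(I=I_\bullet\sqcup I_\circ,\tau)$ is irreducible. Fix a maximal torus and a Borel subgroup $H\subset B\subset G$ such that $\theta$ acts on the weights of $H$ by $-w_\bullet\tau$. Then $KB$ is open in $G$. Let $\sigma$ be the pinned automorphism with $-w_\bullet\tau=w_\bullet w_0\sigma$. The involution $\theta$ is conjugation by an element $\vartheta$ of the component $G\sigma$ of $G\rtimes\langle\sigma\rangle$.

The group $K$ is connected. Write $\fk=\fs\oplus\fz$ with $\fs$ semisimple and $\fz$ central. Let $T$ be a maximal torus of $K$, with character lattice $X$. Let $Q$, $W$, $\rho$ and $N$ be the root lattice, the Weyl group, the half sum of the positive roots and the number of positive roots of $K$. Put $\fh=X\otimes\BC$. We identify $\fh$ with $\operatorname{Lie}T$ by the invariant form of $\fg$ for which short roots have square length $2$. Put $W_G=N_G(T)/Z_G(T)$. We use the following standard facts; for the first see \cite{Mo}.

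\smallskip
(a) \emph{The quotient $\GG$ is an affine space and a finite quotient of $\vartheta T$. Its coordinate ring is spanned by the characters $\chi_V$ of $G\rtimes\langle\sigma\rangle$-modules. The set $\vartheta T$ is conjugate to $H^\sigma\sigma$.}

(b) \emph{For $\nu\in X$ there is a simple $G$-module $V^\nu$ whose $T$-weights lie in the convex hull of $W_G\nu$, and in which the weights $W_G\nu$ have multiplicity one. The characters of these modules span $\BZ[X]^{W_G}$.}

(c) \emph{The subgroup of $X/Q$ generated by the $T$-weights of $\fg$ is zero if $\theta$ is outer or trivial. If $\theta\ne1$ is inner and $\fz=0$, it has order two and is detected by $\vartheta$. If $\fz\neq0$, it embeds in $\fz^*$.}

(d) \emph{Twice any weight of $\fs$ is the restriction of an element of $X$. Every coroot of $K$ takes an odd value on $X$, except for the coroots of short roots when $(G,K)=(\mathrm{SL}_{2n+1},\mathrm{SO}_{2n+1})$.}

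\subsection{Quantum groups}\label{sec:qg}
Until Section~\ref{sec:properties} we also allow $\ell=1$. For a rational number $r$ with denominator prime to $\ell$, put $q^r=\zeta^re^{r\hbar}$. By \eqref{eq:ell} the form on $X$ is perfect over the ring of such numbers. For $\lambda\in\frac12X$, let $q^\lambda\in T(R)$ be the point $\mu\mapsto q^{(\lambda,\mu)}$. A bar or a subscript $\zeta$ denotes reduction modulo $\hbar$. Let $\BF$ be an algebraic closure of $\BC(q)$. We fix embeddings of $\BF$ in the algebraic closure of $R[\hbar^{-1}]$, for the given $\zeta$ and for $\zeta=1$, compatible with the powers $q^r$.

Let $\U$ be the simply connected quantum group of $\fg$, with Lusztig's coproduct. Let $\U_R$ be its De Concini--Kac--Procesi form \cite{DCKP,DCP}. A \emph{lattice} is a type 1 module over Lusztig's divided power form that is free of finite rank over $R$. We use the same letter for a $G$-module and for a lattice with the same character. The Frobenius pull-back of a $G$-module $V$ is denoted by $V^\Fr$.

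The algebra $\U_\zeta$ is free over its Frobenius centre $Z_\Fr$, which carries the Poisson bracket $[\cdot,\cdot]/\hbar$. Let $\fm\subset Z_\Fr$ be the augmentation ideal and $\fu=\U_\zeta/\fm\U_\zeta$. If $\tilde z$ lifts $z\in\fm$ and has counit zero, then $\tilde z/\hbar$ preserves lattices and acts on the modules $V^\Fr$ through an element of $\fg$. This identifies $\fm/\fm^2$ with $\fg$ as a Lie algebra.

The universal $R$-matrix $\CR$ lies in a completion of $\U^{\geq0}\otimes\U^{\leq0}$ and has Cartan part $q^{-(\cdot,\cdot)}$. For a lattice $V$, both $\CR$ and $\CR_{21}$ lie in $\U_R\otimes\End V$. The product formula for $\CR$ gives the following.

\smallskip
(a) \emph{On $V^\Fr$, the matrices $\CR$ and $\CR_{21}$ have entries in $Z_\Fr$ and are congruent to $1$ modulo $\fm$. Moreover $\CR_{21}\CR\equiv1-2\ell^2\Omega_\fg$ modulo $\fm^2$, where $\Omega_\fg\in\fg\otimes\fg$ is the Casimir tensor.}
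\smallskip

Let $\U^\fk$ be the quantum group of $K$ for the form above, with Cartan generators $K_\mu$, $\mu\in X$. We define $\U^\fk_R$ and $\fu^\fk$ in the same way. The completion $\widehat\U^\fk$ does not change if $X$ is enlarged by an index prime to $\ell$. By \eqref{eq:ell}, the results on simply connected quantum groups therefore apply to it.

\subsection{The $\imath$quantum groups}
Let $\U^\imath\subset\U$ be the right coideal subalgebra generated by
\[
F_i+\varsigma_iT_{w_\bullet}(E_{\tau i})K_i^{-1}\ (i\in I_\circ),\qquad E_j,\ F_j\ (j\in I_\bullet),\qquad K_\mu\ (\theta\mu=\mu).
\]
We take the parameters $\varsigma_i\in\pm q^{\BZ/2}$ of \cite[\S2.2]{SZ}. If $\fz=0$, any other admissible choice in $\pm q^{\BZ/2}$ differs from this one by a torus automorphism. Put $\U^\imath_R=\U^\imath\cap\U_R$, and write $\delta$ for the coaction.

\subsubsection{The $K$-matrix}
By \cite{BK,Ko20} there is an element $k$ in the completion of $\U\sigma$ that commutes with $\U^\imath$. It sends a vector of weight $\mu$ to a sum of vectors of weights $\geq\theta\mu$. Both $k$ and $k^{-1}$ lie in the completed divided power form, by the integrality of the quasi $K$-matrix \cite[Theorem 5.3]{BW18}. By \cite{Ko20}, the element $\CK=\CR_{21}(1\otimes k)\CR$ has its first leg in $\U^\imath$ and commutes with $\delta(\U^\imath)$. If we number only the legs that act on modules, then
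\begin{equation}\label{eq:K}
(\delta\otimes1)\CK=\CR_{21}\CK_2\CR_{12},\qquad \CK_{V\otimes V'}=\CR_{21}\CK_2\CR_{12}\CK_1 .
\end{equation}
Let $v$ act on the simple $\U$-module of highest weight $\mu$ by $q^{-(\mu,\mu+2\rho_G)}$. By \cite[Theorem II]{Ko20}, the formula
\[
z(\chi_V)=\tr_V(K_{-2\rho_G}v^{-1}\CK)
\]
defines an algebra homomorphism $z$ from $R[\GG]$ to the centre of $\U^\imath_R$.

\subsubsection{The Frobenius centre}
Let $G^*$ be the dual Poisson--Lie group. Let $K^\perp$ be the identity component of the subgroup of pairs $(g,\theta g)$ in $G^*$.

\begin{thm}[{\cite[\S\S1.3--1.6, 1.8]{SZ}; \cite{So24} for $\ell=1$}]\label{thm:SZ}\leavevmode
\begin{enumerate}
\item The algebra $\U^\imath_\zeta$ is free of rank $\ell^{\dim\fk}$ over a central subalgebra $Z^\imath_\Fr$, which is the coideal Poisson subalgebra $\BC[K^\perp\backslash G^*]$ of $Z_\Fr=\BC[G^*]$. If $\fm^\imath$ is its augmentation ideal, then $\fu^\imath=\U^\imath_\zeta/\fm^\imath\U^\imath_\zeta$ embeds in $\fu$.
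\item The centre of $\U^\imath_\zeta$ is generated by $Z^\imath_\Fr$ and the image of $z$. It has rank $\ell^{\dim T}$ over $Z^\imath_\Fr$.
\item A simple $\U^\imath_\zeta$-module has dimension at most $\ell^N$. Equality holds if it lies over a point $(g_1,g_2)$ such that the $\theta$-twisted conjugacy class of $\theta(g_1)^{-1}g_2$ has maximal dimension.
\end{enumerate}
\end{thm}

By (1), after conjugating $\theta$ by $H$ if necessary, $\fm^\imath/(\fm^\imath)^2$ is the subalgebra $\fk$ of $\fm/\fm^2=\fg$. The kernel of $\U^\imath_R\to\fu^\imath$ is generated by $\hbar$ and by elements that are central modulo $\hbar$. Hence $\widehat\U^\imath$ is flat over $R$, and its reduction is the $\fm^\imath$-adic completion of $\U^\imath_\zeta$.

\subsection{The affine Weyl group}\label{sec:affine}
The groups $W_\aff=W\ltimes\ell Q$ and $W_\ext=W\ltimes\ell X$ act on $X$. From now on we use this action without a $\rho$-shift. Let $C$ be the alcove defined by $0<\alpha^\vee<\ell$ for all positive roots $\alpha$. Let $W_\lambda$ be the stabilizer of $\lambda$ in $W_\ext$. The torsion of $X/Q$ is prime to $\ell$. So if $x\in W_\ext$ and $x\mu-\mu\in Q$, then $x\in W_\aff$. In particular $W_\lambda$ is a reflection group, and the usual inequality for reflection groups gives the following.

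\smallskip
(a) \emph{Let $\lambda,\mu\in X\cap\overline C$ and $\mu'\in W_\ext\mu\cap(\mu+Q)$. Then $|\mu'-\lambda|\geq|\mu-\lambda|$, with equality if and only if $\mu'\in W_\lambda\mu$.}

\begin{lemma}\label{le:weights}
Assume \eqref{eq:ell}.
\begin{enumerate}
\item The set $X\cap C$ is nonempty. Every wall of $C$ contains a point of $X\cap\overline C$ that lies on no other wall, except for the affine wall when $(G,K)=(\mathrm{SL}_{2n+1},\mathrm{SO}_{2n+1})$.
\item Every class in $X/\ell X$ has a representative with the same stabilizer in $W_G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use \S\ref{sec:sym}(d). A weight with all simple coroot values at most $2$ has value at most $2h-2$ on each highest coroot. Values in $\{0,2\}$ give a point of $C$ and points on the linear walls. For the affine wall of a highest coroot $\alpha_0^\vee$, take $\nu\in X$ with $\alpha_0^\vee(\nu)$ odd and all simple coroot values in $\{1,2\}$. Then $(\ell-\alpha_0^\vee(\nu))/2$ is an integer $\geq2$. The coefficients of $\alpha_0^\vee$ include $1$, or both $2$ and $3$. So we reach the wall by adding twice a dominant weight of that simple factor.

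(2) An element $t\in T$ with $t^\ell=1$ has order prime to the bad primes, so its centralizer in $G$ is a Levi subgroup $L$. Since $\ell$ is prime to $|Z(G)|$, we have $t=\eta(\zeta)$ for a cocharacter $\eta$ of $Z(L)^\circ$. Replacing $\eta$ by $\frac{\ell+1}2(\eta+\theta\eta)$, we may assume that it is a cocharacter of $T$. Its multiple by a suitable integer congruent to $1$ modulo $\ell$ lies in $X$. Apply this to $t=\zeta^\mu$.
\end{proof}

Let $S=R[[\fh]]$, and let $b$ denote the formal point of $\fh$. For $\lambda\in X$, write $(\lambda,b)$ for the point $q^{-2\lambda}\exp(-2\ell b)$ of $T$. For $x=t_{\ell\eta}w\in W_\ext$ put
\[
x*b=wb-\hbar\eta .
\]
Then $w(\lambda,b)=(x\lambda,x*b)$. So the completion of $R[T]^W$ along the $\ell$-torsion of $T$ is
\[
\CZ=\prod_{\lambda\in X/W_\ext}S^{W_\lambda}.
\]
Multiplication by $q^{-2\nu}$ takes $(\lambda,b)$ to $(\lambda+\nu,b)$.

\section{Central characters}

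\subsection{Tensor products}
For a $\U$-module $V$, consider the bimodule $\U^\imath\otimes V$. The left action is through $\delta$ and the right action is by multiplication. It represents the functor $M\mapsto M\otimes V$. For $\nu\in X$, let $\Gamma_\nu\subset(\GG)^2$ be the set of pairs $([q^{-2\nu}t],[t])$ with $t\in\vartheta T$. The next lemma is a twisted analogue of Kostant's theorem on tensor products.

\begin{lemma}\label{le:kostant}
The bimodule $\U^\imath\otimes V$ is annihilated by the ideal of $\bigcup_\nu\Gamma_\nu$, where $\nu$ runs over the $T$-weights of $V$. If $\sigma=1$, then $\CK$ is a bimodule endomorphism, and its eigenvalue on $\Gamma_\nu$ is $q^{-(\nu,\nu)}\nu(t)$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the space of matrix coefficients of type 1 modules, viewed as functions on $\U\sigma$. It has a unique algebra structure for which the tautological matrices $L$ satisfy $\CR_{12}L_{V\otimes V'}=L_2\CR_{12}L_1$. This is the reflection equation algebra \cite[\S7.4]{Ma}. It is a module algebra for the adjoint action, the quantum traces $z(f)$ are central in it, and it has the coaction $\delta(L)=\CR_{21}L_2\CR_{12}$. By \eqref{eq:K}, the assignment $L\mapsto v^{-1}\CK$ is a homomorphism of comodule algebras $\mathcal C\to\U^\imath$.

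Solving the defining relation for $L_2L_1$ gives a formula of the shape
\[
(\varphi\psi)(u)=\sum\psi(a\,u_{(1)})\,\varphi(c\,u_{(2)}c'),\qquad a\in\U^{\geq0},\quad c,c'\in\U^{\leq0},
\]
where $acc'$ has weight zero. Hence the annihilator $\mathcal I$ of $\U^{\geq0}\sigma$ is a left ideal. For a $\sigma$-invariant weight $\mu$, let $e_\mu\in\mathcal C/\mathcal I$ be the function that equals $\mu$ on $\U^0\sigma$ and vanishes in positive weights. The formula shows that $\mathcal Ie_\mu=0$. So $1\mapsto e_\mu$ defines an endomorphism of $\mathcal C/\mathcal I$, and these endomorphisms multiply as characters do. On the vector $1$ the matrices $L$ are triangular, with diagonal entries given by the $e_\mu$. Therefore $z(f)$ acts on $\mathcal C/\mathcal I$ by $f(t)$, where $t$ is the point with coordinates $q^{-2(\rho_G,\mu)}e_\mu$.

Let $m\in V$ have weight $\nu$. Apply the identity $\delta(L)\CR_{12}^{-1}=\CR_{21}L_2$ to $1\otimes m$. We work modulo the submodule generated by the vectors $e_\mu\otimes m'$ with $m'$ of greater height. The left side becomes $\delta(L)K_\nu$. The right side is triangular, and its diagonal is that of $K_{-\nu}L$. Taking quantum traces, we get
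\[
\delta(z(f))(1\otimes m)\equiv f(q^{-2\nu}t)(1\otimes m).
\]
It follows that
\[
\Phi=\prod_\nu\big(\delta(z(f))-f(q^{-2\nu}t)\big)
\]
annihilates $1\otimes V$. The product is over the distinct $T$-weights of $V$. Its coefficients are invariant functions of $t$, so $\Phi\in\mathcal C\otimes\End V$. Like $z(f)$ and $\delta(z(f))$, it is an $\End V$-valued function equivariant for the adjoint action. It vanishes on $\U^{\geq0}\sigma$. If $\Phi\neq0$, then a multiple of $\Phi$ specializes at $q=1$ to a nonzero equivariant map $G\sigma\to\End V$ that vanishes on $B\sigma$. This is impossible, since the conjugates of $B\sigma$ cover $G\sigma$. So $\Phi=0$.

For general $f$ the roots $f(q^{-2\nu}t)$ are distinct. After inverting the centre, the operators $\delta(z(f))$ are therefore semisimple, with joint spectrum in $\bigcup\Gamma_\nu$. The first assertion follows because $\U^\imath$ is a domain.

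If $\sigma=1$, then $L\mapsto\CR_{21}\CR$ embeds $\mathcal C$ in $\U$, and $vL$ goes to $\Delta(v)(v^{-1}\otimes1)$. A Verma module of highest weight $\mu$ has $t=q^{-2(\mu+\rho_G)}$. On the Verma subquotient of highest weight $\mu+\nu$ of its tensor product with $V$, this element acts by $q^{-(\nu,\nu)}\nu(t)$. Verma modules are jointly faithful, which gives the second assertion.
\end{proof}

\subsection{The Frobenius centre}
Let $\psi:\GG\to\GG$ be induced by the $\ell$th power map. It is finite and flat of degree $\ell^{\dim T}$. Let $Z$ be the $\fm^\imath$-adic completion of $Z^\imath_\Fr$.

\begin{lemma}\label{le:frob}
There are $\vartheta'\in\vartheta Z(G)$ and $y\in\fm^\imath Z\otimes\fk$ such that
\[
z(f\circ\psi)\equiv f(\vartheta'\exp y)\pmod\hbar\qquad\text{for all }f\in\BC[\GG].
\]
The linear term of $y$ is $-2\ell^2\Omega_\fk\in\fk\otimes\fk$.
\end{lemma}

\begin{proof}
The quantum trace that defines $z$ makes sense on subquotients of reductions of lattices, and it is additive. The character of $V^\Fr$ is $\chi_V\circ\psi$. So $z(\chi_V\circ\psi)$ reduces to the trace of $\CK$ on $V^\Fr$.

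By \S\ref{sec:qg}(a), the entries of $\CK$ on $V^\Fr$ lie in $Z_\Fr\cap\U^\imath_\zeta$. Choose a local basis of $\U^\imath_\zeta$ over $Z^\imath_\Fr$ containing $1$. It is independent in $\fu$, and hence over $Z_\Fr$. Thus the entries lie in $Z$. The $R$-matrix is trivial on tensor products of Frobenius pull-backs. By \eqref{eq:K} and Tannaka duality, $\CK$ defines a point $\kappa\in G\sigma(Z)$.

The value $\vartheta'$ of $\kappa$ at the closed point is the action of $k$. It commutes with $\tilde z/\hbar$ for $z\in\fm^\imath$, so it centralizes $K$. The effect of $k$ on weights shows that $\vartheta'\vartheta^{-1}\in B$. An element of $B$ that centralizes $K$ fixes the open $K$-orbit in $G/B$ pointwise, so it is central in $G$.

Write $\fg=\fk\oplus\mathfrak p$. There are unique formal elements $p$ of $\mathfrak p$ and $y$ of $\fk$ with $\kappa=e^p\vartheta'e^ye^{-p}$. Since $\kappa=\CR_{21}\vartheta'\CR$, the linear term of $y$ is the projection to $\fk$ of the linear term of $\CR_{21}\CR$. This is $-2\ell^2\Omega_\fk$.
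\end{proof}

\subsection{Two rigidity lemmas}
Let $D$ be the $R$-algebra generated by $\fk$ with relations $xy-yx=\hbar[x,y]$, completed at the ideal generated by $\fk$ and $\hbar$. The Harish-Chandra isomorphism identifies its centre with $S^W$. On a $\fk$-module of highest weight $\lambda$, where $x\in\fk\subset D$ acts by $\hbar x$, the central character is $\hbar(\lambda+\rho)$. We identify $\BC[\fh]^W$ with $\BC[\fk^*]^K$. A homomorphism defined on $S^W$ or on $\BC[[\fh]]^W$ \emph{preserves leading terms} if, modulo $\hbar$, it sends every homogeneous invariant $f$ to $f$ plus terms of higher degree.

\begin{lemma}\label{le:levi}
Let $D_1$ be an $\hbar$-adically complete flat $R$-algebra. Suppose that $\overline D_1$ is a commutative power series ring whose Poisson bracket vanishes at the origin, with cotangent Lie algebra $\fk$. Let $\iota$ be a homomorphism from $S^W$ to the centre of $D_1$ that preserves leading terms. Then there is an isomorphism $D_1\cong D$ under which $\iota$ becomes an automorphism of $S^W$ that preserves leading terms and fixes the linear invariants.
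\end{lemma}

\begin{proof}
The maximal ideal of $D_1$ is a Lie algebra for $[\cdot,\cdot]/\hbar$. It is an extension of $\fk$ by a prosolvable Lie algebra. Lift $\fs$ by Levi's theorem, and lift $\fz$ by $\iota$. The resulting map $D\to D_1$ is an isomorphism modulo $\hbar$, and hence an isomorphism.
\end{proof}

\begin{lemma}\label{le:rigid}
Let $\phi$ be an automorphism of $S^W$ that preserves leading terms and fixes the linear invariants. View it as a map on points. Suppose that there are a regular $\nu\in\fh$, a finite $W$-stable set $E\subset\fh$ and a Zariski dense set $\Xi\subset\fh$ such that
\[
\phi(\hbar(x+\nu))\in\phi(\hbar x)+\hbar E\pmod W\qquad\text{for all }x\in\Xi .
\]
Then $\phi$ is the identity.
\end{lemma}

\begin{proof}
Let $\mathbb K$ be the completion of $\BC(\fh)$ for the order of vanishing at $0$. The map $\fh\to\fh/W$ is generically \'etale. By Hensel's lemma, $\phi$ has a unique lift $\tilde\phi(b)=b+g(b)$ with $g\in\fh\otimes\mathbb K[[\hbar]]$ and with $\bar g$ of order at least $2$. By uniqueness, $g$ is $W$-equivariant.

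For an invariant polynomial $f$, the product
\[
\prod_{e\in E}\big(f(\tilde\phi(b+\hbar\nu))-f(\tilde\phi(b)+\hbar e)\big)
\]
lies in $S$ and vanishes on $\hbar\Xi$. So it is zero. A vector space is not a finite union of proper subspaces, so one $e$ works for all $f$. Comparing modulo $\hbar$, we obtain $\tilde\phi(b+\hbar\nu)=\tilde\phi(b)+\hbar e$. The coefficient of $\hbar$ gives $\partial_\nu\bar g=e-\nu$. The left side has positive order, so $e=\nu$.

Now $g(b+\hbar\nu)=g(b)$, and hence $\partial_\nu g=0$. The same holds for all $w\nu$, and their span contains the roots. So $g(wb)=g(b)$. By equivariance $g$ takes values in $\fz$. Since $\phi$ fixes the linear invariants, $g=0$.
\end{proof}

\subsection{The modules at generic $q$}

\begin{proposition}\label{prop:generic}
There are pairwise non-isomorphic simple $\U^\imath$-modules $M_\lambda$ over $\BF$, for $\lambda\in X^+$, with the following properties.
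\begin{enumerate}
\item The dimension of $M_\lambda$ is given by Weyl's formula. For a type 1 $\U$-module $V$, both $V$ and $M_\lambda\otimes V$ are direct sums of modules $M_\mu$, with the same multiplicities as for $K$.
\item There is $\vartheta_q\in\vartheta Z(G)Z(K)^\circ(\BF)$ such that $z(f)$ acts on $M_\lambda$ by $f(\vartheta_q\,q^{-2(\lambda+\rho)})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\ell=1$. By Luna's slice theorem, the coordinate $a\mapsto\vartheta_q\exp(-2a)$ identifies the completion of $R[\GG]$ at $\vartheta'$ with $S^W$. Here $\vartheta_q\in\vartheta'\exp(\fz\otimes\hbar R)$ is chosen so that the linear invariants vanish on the trivial module. By Lemma~\ref{le:frob}, the resulting map $S^W\to\widehat\U^\imath$ preserves leading terms. Lemma~\ref{le:levi} gives an isomorphism $\widehat\U^\imath\cong D$ and an automorphism $\phi$.

The elements $x/\hbar$, for $x\in\fk$, make each lattice $V$ a $\fk$-module that deforms the classical one. By Lemma~\ref{le:kostant}, an element $x\in\fz$ satisfies $\prod_c(x-\hbar c)=0$ on $V$, where $c$ runs over the distinct values $\nu(x)$. So $\fz$ acts semisimply with constant eigenvalues. Modules over $\fs$ are rigid. Hence $V$ decomposes as it does for $K$, and so does the tensor product of a summand with another lattice. Every simple $K$-module occurs in some $G$-module. The summands are defined over $\BF$, and (1) follows.

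The $a$-coordinate of the central character of $M_\lambda$ is $\phi(\hbar(\lambda+\rho))$. Fix a regular $\nu\in X^+$. Then $M_{\lambda+\nu}$ is a summand of $M_\lambda\otimes V^\nu$ when $\lambda$ is far from the walls. Lemmas~\ref{le:kostant} and \ref{le:rigid} show that $\phi$ is the identity. This proves the formula in (2). The case $\lambda=0$ shows that $\vartheta_q$ is algebraic over $\BC(q)$.
\end{proof}

\subsection{The common properties}\label{sec:properties}
From now on we assume \eqref{eq:ell}. For $\U^\fk$, the symbol $M_\lambda$ denotes the simple module of highest weight $\lambda$. We also write $\Gamma_\nu\subset(\Spec\CZ)^2$ for the image of the graph of multiplication by $q^{-2\nu}$.

\begin{proposition}\label{prop:axioms}
Let $A$ be $\widehat\U^\imath$ or $\widehat\U^\fk$, and let $Z\subset\overline A$ be the completed Frobenius centre.
\begin{enumerate}
\item The ring $Z$ is a power series ring with cotangent Lie algebra $\fk$, and $\overline A$ is free of finite rank over it.
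\item The algebra $A$ is a $\CZ$-algebra, and $\CZ$ acts on $M_\lambda$ through the point $q^{-2(\lambda+\rho)}$. In particular $A=\prod_{\lambda\in X/W_\ext}A_\lambda$.
\item The diagonal copy of $\BC[[\fh]]^W$ in $\overline\CZ$ maps into $Z$, preserving leading terms. The centre of $\overline A_\lambda$ is
\[
Z_\lambda=Z\otimes_{\BC[[\fh]]^W}\BC[[\fh]]^{W_\lambda},
\]
and $\overline A_\lambda$ is Azumaya of degree $\ell^N$ outside a subset of codimension at least $2$.
\item For a $G$-module $V$ and $c\in X/Q$ there is an $A$-bimodule $\CB(V,c)$, finitely generated and projective on each side, such that the two actions of $Z$ on its reduction agree. It is annihilated by the ideal of $\bigcup\Gamma_\nu$, where $\nu$ runs over the weights of $V$ in $c$. For $\lambda$ far from the walls,
\[
\CB(V,c)\otimes_AM_\lambda\cong\bigoplus_{\nu\in c}M_{\lambda+\nu}^{\oplus\dim V_\nu}.
\]
\end{enumerate}
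\end{proposition}

\begin{proof}
For $\widehat\U^\fk$, parts (1)--(3) are the results of \cite{DCKP,DCKPb,DCP} together with the Harish-Chandra isomorphism. In (4) one tensors with a lattice whose character is the $c$-part of that of $V$.

Let $A=\widehat\U^\imath$. Part (1) is Theorem~\ref{thm:SZ}(1).

(2) The central character of the trivial module takes values in $R$. So $\vartheta_q$ is integral over $R$. By Lemma~\ref{le:frob}, the $\ell$th power of its reduction is conjugate to $\vartheta'$. The centralizer of this power contains $K$ and is conjugate to $K$, so it equals $K$. We use such a conjugation to identify the cotangent Lie algebra with $\fk$.

By Luna's slice theorem, the map $T/W\to\GG$ given by $s\mapsto[\vartheta_qs]$ is \'etale at the $\ell$-torsion points. It maps them bijectively onto $\psi^{-1}([\vartheta'])$, since an element commutes with its $\ell$th power. In particular $\vartheta_q$ is defined over $R$, and $\CZ$ is the completion of $R[\GG]$ along this fibre. Part (2) now follows from Lemma~\ref{le:frob} and Proposition~\ref{prop:generic}.

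(3) Modulo $\hbar$ we have $(\lambda,b)^\ell=\exp(-2\ell^2b)$. So the first assertion is Lemma~\ref{le:frob}. The ring $\prod Z_\lambda$ is free of rank $\ell^{\dim T}$ over $Z$. By Theorem~\ref{thm:SZ}(2) it surjects onto the centre, which has the same rank. Hence the two are equal.

The map in Theorem~\ref{thm:SZ}(3) has differential $(x_1,x_2)\mapsto x_2-\theta x_1$ at the identity. Its image projects onto $\fk$, so the map is transversal to the twisted class of the identity. The non-regular elements of $\fk$ have codimension at least $3$. The Azumaya property follows from Theorem~\ref{thm:SZ}(3) and the Artin--Procesi theorem.

(4) We may assume that $V$ is simple. Put $\CB(V)=A\otimes V$. It is free on the right, and the antipode shows that it is free on the left. The two actions of $Z$ agree because $Z^\imath_\Fr$ is a coideal of $Z_\Fr$, and $\fm$ annihilates $\overline V$. Lemma~\ref{le:kostant} gives its annihilator, and Proposition~\ref{prop:generic} gives its effect on $M_\lambda$.

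It remains to separate the classes $c$. It suffices to find a bimodule endomorphism whose eigenvalues on different classes are distinct at the closed points. We use \S\ref{sec:sym}(c). If $\theta$ is outer or trivial, only one class occurs. If $\theta$ is inner and $\fz=0$, take $\CK^\ell$. By Lemma~\ref{le:kostant} its eigenvalue at a closed point of $\Gamma_\nu$ is $\nu(\vartheta_q)^\ell$, which changes sign with the class. If $\fz\neq0$, take $0\neq\gamma\in X^W$ and let $f=\gamma^\ell\in\CZ$. Then $\bar f\in Z$. So $(f_{\mathrm{left}}f_{\mathrm{right}}^{-1}-1)/\hbar$ is an endomorphism, with eigenvalue $-2\ell(\gamma,\nu)$ modulo $\hbar$.
\end{proof}

\section{The isomorphism theorem}

In Sections~\ref{sec:St}--\ref{sec:wall}, $A$ is either of the two algebras. We write bimodules as functors.

\subsection{The Steinberg block}\label{sec:St}

\begin{proposition}\label{prop:St}
There is an isomorphism of $S^W$-algebras $A_0\cong\operatorname{Mat}_{\ell^N}(D)$.
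\end{proposition}

\begin{proof}
We have $Z_0=Z$, and $\overline A_0$ is free over $Z$. The determinant of the map $\overline A_0\otimes\overline A_0^{\mathrm{op}}\to\End_Z\overline A_0$ is invertible in codimension one, and hence invertible. So $\overline A_0$ is Azumaya over a complete local ring with residue field $\BC$. Lifting matrix units gives $A_0\cong\operatorname{Mat}_{\ell^N}(eAe)$ for an idempotent $e$, with $\overline{eAe}=Z$. Lemma~\ref{le:levi} gives $eAe\cong D$ and an automorphism $\phi$ of $S^W$. We must show that $\phi$ is the identity.

For $x\in X^++\rho$, the module $L_x=eM_{\ell x-\rho}$ has $b=\hbar x$. As a $\fk$-module it is simple, with Harish-Chandra character $\phi^{-1}(\hbar x)$. Fix a regular $\nu\in X^+$ and put $\CB=e\CB(V^{\ell\nu},\ell\nu+Q)e$. For $x$ far from the walls, $L_{x+\nu}$ is a summand of $\CB\otimes_DL_x$.

The Lie algebra $\fs$ acts on $\CB$ by $m\mapsto(ym-my)/\hbar$. By complete reducibility and Nakayama's lemma, $\CB$ is generated as a right module by a finite-dimensional $\fs$-submodule $V'$. So $L_{x+\nu}$ is a quotient of the $\fs$-module $V'\otimes L_x$. The highest weights of $L_x$ and $L_{x+\nu}$ therefore differ by an element of a fixed finite set. Now apply Lemma~\ref{le:rigid} to $\phi^{-1}$.
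\end{proof}

We fix this isomorphism. It identifies $Z$ with $\BC[[\fk^*]]$, compatibly with the Chevalley map. So the rings $Z_\lambda$ are the same for both algebras. It also lets us compute ranks.

\smallskip
(a) \emph{Let $F$ be a direct summand of a composite of the functors $\CB(V,c)$. Let $n$ be the length of $FM_{\ell x-\rho}$ for $x$ far from the walls. Then $\overline{F(Ae)}$ has rank $n\ell^N$ over $Z$.}
\smallskip

Indeed, $F(Ae)$ is a free right module over the local ring $D$. Its rank equals $\ell^N\dim FM_{\ell x-\rho}/\dim M_{\ell x-\rho}$. By Weyl's dimension formula this tends to $n\ell^N$ as $x$ moves away from the walls.

\subsection{The regular locus}\label{sec:reg}
Let $Y_\lambda\subset\Spec Z_\lambda$ be the preimage of the regular locus of $\fk^*$. By Kostant's theorems, $Z_\lambda$ is a normal Cohen--Macaulay domain, $Y_\lambda$ is regular, and its complement has codimension at least $3$. A finite $Z_\lambda$-module that is free over $Z$ gives a vector bundle on $Y_\lambda$. It is the module of sections of this bundle, and the bundle has $H^1=0$. This applies to the homomorphisms between projective $\overline A_\lambda$-modules.

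\begin{lemma}\label{le:split}
On $Y_\mu$, the algebra $\overline A_\mu$ is the endomorphism algebra of a vector bundle.
\end{lemma}

\begin{proof}
It is Azumaya on $Y_\mu$ by the determinant argument above. Since $Y_\mu$ is regular, it suffices to show that its generic fibre has index one. Let $n_V$ be the number of weights of $V$ congruent to $\mu$ modulo $\ell X$, counted with multiplicity. By \S\ref{sec:St}(a), the $\mu$-component of the reduction of $\bigoplus_c\CB(V,c)e$ has rank $n_V\ell^N$ over $Z_\mu$. So the index divides $n_V$, also for virtual $V$. By \S\ref{sec:sym}(b) and Lemma~\ref{le:weights}(2), some orbit sum is a virtual character with $n_V=1$.
\end{proof}

For $\lambda,\mu\in X\cap\overline C$, let $T_\lambda^\mu$ be the $(A_\mu,A_\lambda)$-component of $\CB(V^{\mu-\lambda},\mu-\lambda+Q)$. By \S\ref{sec:sym}(b) and \S\ref{sec:affine}(a), the weights that contribute are those with $\lambda+\nu\in W_\lambda\mu$. Each has multiplicity one. So the actions of $S^{W_\mu}$ and $S^{W_\lambda}$ on $T_\lambda^\mu$ factor through the subring of $S$ that they generate.

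Fix $\lambda\in X\cap C$, and write $Y=Y_\lambda$. If $(G,K)=(\mathrm{SL}_{2n+1},\mathrm{SO}_{2n+1})$, we take
\begin{equation}\label{eq:lambda}
\lambda=\tfrac12(\ell-1,\ell-3,\dots,\ell-2n+1)\in\BZ^n=X .
\end{equation}
Put $P=T_0^\lambda(Ae)$. By \S\ref{sec:St}(a), $\overline P$ has rank $\ell^N$ over $Z_\lambda$. So it splits $\overline A_\lambda$ on $Y$, and $\End\overline P=Z_\lambda$. It follows that
\[
\End(P)^{\mathrm{op}}=\widetilde D,\qquad\text{where }\widetilde D=D\otimes_{S^W}S .
\]
Put $\V=\Hom(P,-)$. Let $\CE$ be the vector bundle on $Y$ defined by $\overline{\V A_\lambda}$. We write $\add\CE$ for the category of direct summands of the powers of $\CE$.

\begin{lemma}\label{le:V}
The functor $\V$ identifies the projective $\overline A_\lambda$-modules with $\add\CE$. It is fully faithful from projective $A_\lambda$-modules to $\widetilde D$-modules. If two finitely generated $\widetilde D$-modules are $R$-flat and their reductions are the section modules of bundles in $\add\CE$, then every homomorphism between the reductions lifts.
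\end{lemma}

\begin{proof}
On $Y$ the functor $\V$ is an equivalence modulo $\hbar$, and homomorphisms of projective modules are determined on $Y$. This proves the first assertion. The second follows by flatness and Nakayama's lemma. For the third, the obstructions lie in $\Ext^1_{Z_\lambda}$ between the reductions. This group embeds in a sum of copies of $H^1(Y,\mathcal End\,\CE)=0$.
\end{proof}

Let $\mu\in X\cap\overline C$, and let $\pi:Y\to Y_\mu$ be the projection. Choose a splitting as in Lemma~\ref{le:split}. The reductions of $T_\lambda^\mu$ and $T_\mu^\lambda$ are $Z_\lambda$-modules that are free over $Z$. In terms of the splittings they are therefore the functors
\begin{equation}\label{eq:T}
T_\lambda^\mu=\pi_*(L_1\otimes-),\qquad T_\mu^\lambda=L_2\otimes\pi^*(-)
\end{equation}
for vector bundles $L_1$ and $L_2$ on $Y$. The lengths in \S\ref{sec:St}(a) for $T_\lambda^\mu T_0^\lambda$ and $T_\mu^\lambda T_\lambda^\mu T_0^\lambda$ are $|W|$ and $|W||W_\mu|$. Hence $L_1$ and $L_2$ are line bundles.

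\subsection{Wall-crossing}\label{sec:wall}
Let $\Theta$ be an $A_\lambda$-bimodule that is a direct summand of a composite of the $\CB(V,c)$. The $\widetilde D$-bimodule $\V\Theta P$ reduces to a sheaf $\CN_\Theta$ on $Y\times_{\Spec Z}Y$. Modulo $\hbar$, the functor $\Theta$ acts on $\add\CE$ as the transform with kernel $\CN_\Theta$.

\begin{lemma}\label{le:period}
Suppose that $\Theta$ is annihilated by the ideal of the union of the graphs of $b\mapsto x*b$, for finitely many $x\in W_\aff$ with distinct linear parts. Let $x=t_{\ell\eta}w$ be one of them. Suppose that the restriction of $\CN_\Theta$ to the graph of $w$ is a line bundle modulo torsion. Then the class of this line bundle depends only on $x$, and it is trivial for $x=1$.
\end{lemma}

\begin{proof}
The scheme $Y$ is open in the base change to $Z$ of the Grothendieck--Springer resolution $\tilde\fk$, and its complement has codimension at least $2$. Since $H^1(\tilde\fk,\CO)=0$, the theorem on formal functions shows that a line bundle on this base change is determined by its restriction to the flag variety. So every line bundle on $Y$ is $\CO(\gamma)$ for a unique weight $\gamma$ of $\fs$.

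Let $\fs$ act on a line bundle, compatibly with its action on $Y$. Choose a basis $y_i$ of $\fs$. For $f\in\BC[\fs^*]^K$, the operator
\[
d_f=\sum_i\frac{\partial f}{\partial y_i}\,y_i
\]
is $\CO_Y$-linear. For the natural action on $\CO(\gamma)$ it is the function $\partial_\gamma f$ on $\fh$, with the appropriate sign convention for $\gamma$. Two actions differ by a cocycle with values in $Z_\lambda$. By Whitehead's lemma this is a coboundary, which does not change $d_f$. So the functions $d_f$ determine $\gamma$. They also show that $W$ acts on the classes $\gamma$ in the usual way.

Now $\fs$ acts on $\V\Theta P$ by $m\mapsto(ym-my)/\hbar$, and this action commutes with both actions of $S$. It passes to the line bundle in question. Regard $f$ as an element of the centre $S^W$ of $D$. By the Leibniz rule, $d_f$ is the reduction of $m\mapsto(fm-mf)/\hbar$. At the generic point of the graph of $w$ only the graph of $x$ contributes. There $d_f$ is the reduction of
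\[
\big(f(x*b)-f(b)\big)/\hbar,
\]
which is $-(\partial_\eta f)(wb)$.
\end{proof}

For the reflection $s$ in a wall of $C$, let $\alpha$ be an equation of the hyperplane of its linear part. Let $\Sigma_s\subset Y\times_{\Spec Z}Y$ be the union of the diagonal and the graph of this linear part. The two components meet along the irreducible regular divisor $\alpha=0$.

\begin{lemma}\label{le:wall}
For every wall $s$ there is a functor $\Theta_s$ preserving projective $A_\lambda$-modules whose kernel is a line bundle on $\Sigma_s$. This line bundle is the same for $\widehat\U^\imath$ and $\widehat\U^\fk$. For $\widehat\U^\fk$ one can take the usual wall-crossing functor.
\end{lemma}

\begin{proof}
If $\mu\in X\cap\overline C$ lies on this wall and on no other, put $\Theta_s=T_\mu^\lambda T_\lambda^\mu$. By \eqref{eq:T} its kernel is a line bundle on $\Sigma_s$. For $\widehat\U^\fk$ this covers every wall, since we may enlarge $X$. For $\widehat\U^\imath$, Lemma~\ref{le:weights} leaves only the affine wall of $\mathrm{SO}_{2n+1}$.

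In that case let $V$ be the vector representation of $\mathrm{SL}_{2n+1}$, with $T$-weights $0$ and $\pm\varepsilon_i$. Let $\Theta_s$ be the $(A_\lambda,A_\lambda)$-component of $A\otimes V$. By \eqref{eq:lambda}, only the weights $0$ and $\varepsilon_1$ contribute, and they give the graphs of $1$ and $s$. Both graphs occur, by Proposition~\ref{prop:axioms}(4). By \S\ref{sec:St}(a), the kernel $\CN$ is a sheaf on $\Sigma_s$ that is locally free of rank two over $Y$ and has rank one on each component. So it is a rank two bundle with an endomorphism $\xi$ whose eigenvalues are $\alpha$ and $0$. It is a line bundle on $\Sigma_s$ if and only if $\xi$ vanishes nowhere.

First, $\xi$ is not divisible by $\alpha$. Otherwise $\xi/\alpha$ is an idempotent, and Lemma~\ref{le:period} shows that the identity functor is a summand of $\overline\Theta_s$. But the trivial module lies in the block $\lambda$ by \eqref{eq:lambda}, while $V=M_{\varepsilon_1}$ does not. So $\Theta_s$ annihilates the trivial module, a contradiction.

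Now work in the local ring of a point of $\alpha=0$. It is factorial, so $\xi=uu'^{\,t}$ for column vectors $u$ and $u'$ with $u'^{\,t}u=\alpha$. Since $\alpha$ is prime and does not divide $\xi$, each vector has coprime entries. Since $\alpha$ is a regular parameter, at least one of the vectors is unimodular. The vector $u'$ is unimodular exactly when $\CN/\ker\xi$ is locally free. The vector $u$ is unimodular exactly when $\CN/\ker(\xi-\alpha)$ is locally free. Passing to the dual bundle exchanges these two conditions.

We have $V^*\cong V^\sigma$, and $\CK$ identifies the bimodules $A\otimes V^\sigma$ and $A\otimes V$. So $\Theta_s$ is self-adjoint. This means that the dual of $\CN$ is its pull-back under the exchange of the two factors. The exchange preserves both components of $\Sigma_s$ and fixes their intersection pointwise. Hence the two conditions are equivalent, both hold, and $\xi$ does not vanish.

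It remains to compare the line bundles for the two algebras. By Lemma~\ref{le:period} they agree on each component of $\Sigma_s$. So they differ by a gluing unit on the divisor $\alpha=0$. The ring $Z_\lambda/(\alpha)$ is Cohen--Macaulay, and the complement of this divisor in its spectrum has codimension at least $2$. The unit therefore belongs to $Z_\lambda/(\alpha)$ and lifts to a unit of $Z_\lambda$. So the line bundles are isomorphic.
\end{proof}

\subsection{Comparison of the blocks}
Now let $A=\widehat\U^\imath$ and $A'=\widehat\U^\fk$. Objects attached to $A'$ carry a prime.

\begin{proposition}\label{prop:regular}
We have $\add\CE=\add\CE'$.
\end{proposition}

\begin{proof}
Every indecomposable projective $A'_\lambda$-module is a summand of some $\Theta'_{s_1}\cdots\Theta'_{s_n}P'$. We recall the reason. By adjunction it suffices to show that, for a simple module $L$, the functor $T_\lambda^0$ does not annihilate all the modules $\Theta'_{s_n}\cdots\Theta'_{s_1}L$. Extend $L$, or a multiple of it, to Lusztig's quantum group and write its character in terms of Weyl characters. The operators $\Theta'_s-1$ generate the right action of $W_\aff$ on Weyl characters. After a large regular translation, the finitely many Weyl characters that occur have linearly independent images under $T_\lambda^0$.

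Both $P$ and $P'$ correspond to $\CO_Y$. So Lemma~\ref{le:wall} gives $\add\CE'\subset\add\CE$.

It follows that $\Hom(\CE',\CE)$ is free over $Z$. It is a module over $\End\CE'$, which is $\overline A'_\lambda$ or its opposite. This algebra has finite global dimension, because the De Concini--Kac algebra degenerates to a quasi-polynomial algebra \cite{DCP}. A finite projective resolution of $\Hom(\CE',\CE)$ stays exact modulo the maximal ideal of $Z$. The finite-dimensional Hopf algebra $\fu^\fk$ is self-injective, so the reduction is projective. Hence $\Hom(\CE',\CE)$ is projective. Restricting to $Y$ gives $\CE\in\add\CE'$.
\end{proof}

\begin{proposition}\label{prop:morita}
For every $\mu\in X\cap\overline C$ there is an $S^{W_\mu}$-linear Morita equivalence between $A_\mu$ and $A'_\mu$. It is $Z_\mu$-linear modulo $\hbar$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{le:period} to $T_\mu^\lambda T_\lambda^\mu$, which is supported on the graphs of $W_\mu$. By \eqref{eq:T}, we get $L_2\cong L_1^{-1}$ and $L_2'\cong L_1'^{-1}$. We also get that the class $\gamma$ of $L_1\otimes L_1'^{-1}$ is fixed by the linear parts of $W_\mu$. The stabilizer of $\gamma$ in $W$ is parabolic, and $\CO(\gamma)$ comes from the corresponding partial Grothendieck--Springer resolution. So $\CO(\gamma)$ descends to $Y_\mu$. After changing one splitting bundle, we may assume that $L_i=L_i'$.

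On $Y_\mu$ the composite $T_\lambda^\mu T_\mu^\lambda$ is tensoring with the free sheaf $\pi_*\CO_Y$. Hence $T_\lambda^\mu$ takes projective generators to projective generators. By Proposition~\ref{prop:regular}, we can choose projective generators $\Pi$ of $A_\lambda$ and $\Pi'$ of $A'_\lambda$ that give the same bundle on $Y$. Put
\[
\Lambda=\End(T_\lambda^\mu\Pi),\qquad \Lambda'=\End(T_\lambda^\mu\Pi').
\]
Then \eqref{eq:T} gives a $Z_\mu$-linear isomorphism $\overline\Lambda\cong\overline\Lambda'$. We have to lift it.

The natural map $\Lambda\otimes_{S^{W_\mu}}S\to\End(T_\mu^\lambda T_\lambda^\mu\Pi)$ is an isomorphism, since it is one modulo $\hbar$ by \eqref{eq:T}. The same holds for $\Lambda'$. The two projective modules $T_\mu^\lambda T_\lambda^\mu\Pi$ and $T_\mu^\lambda T_\lambda^\mu\Pi'$ give the same bundle on $Y$. By Lemma~\ref{le:V}, this identification lifts to their images under $\V$. We obtain an $S$-algebra isomorphism
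\[
\Lambda\otimes_{S^{W_\mu}}S\cong\Lambda'\otimes_{S^{W_\mu}}S
\]
whose reduction is the base change of $\overline\Lambda\cong\overline\Lambda'$.

The isomorphisms with this reduction form a torsor under the group of $S$-algebra automorphisms congruent to $1$ modulo $\hbar$. The finite group $W_\mu$ acts on this torsor through its action on $S$. The automorphism group is complete for the congruence filtration, and its graded pieces are $\BC$-vector spaces. By successive averaging, $W_\mu$ has a fixed point in the torsor. Taking invariants gives $\Lambda\cong\Lambda'$.
\end{proof}

\begin{thm}\label{thm:iso}
There is a $\CZ$-algebra isomorphism $\widehat\U^\imath\cong\widehat\U^\fk$ that matches the modules $M_\kappa$ for all $\kappa\in X^+$. It induces an isomorphism of augmented algebras $\fu^\imath\cong\fu^\fk$.
\end{thm}

\begin{proof}
Proposition~\ref{prop:morita} gives a $\CZ$-linear Morita equivalence that is $Z$-linear modulo $\hbar$. After inverting $\hbar$, a finite-dimensional simple $A'$-module is determined by its central character. So the equivalence takes $M_\kappa$ to $M'_\kappa$, and these have the same dimension. The reductions of lattices in the modules $M'_\kappa$ span the rational Grothendieck group of $\fu^\fk$. Hence corresponding simple modules of $\fu^\imath$ and $\fu^\fk$ have the same dimension.

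These dimensions are the multiplicities of the indecomposable projectives in the regular modules. So the equivalence takes $A$ to $A'$, and it is induced by an algebra isomorphism. This isomorphism is $Z$-linear modulo $\hbar$, so it descends to the small quantum groups. The case $\kappa=0$ shows that it preserves the augmentations.
\end{proof}

\section{Representations of the quantum symmetric subgroup}\label{sec:reps}

\subsection{The coalgebras}
Let $\RO_R(G)$ be the $R$-span of the matrix coefficients of lattices. Let $\RO^\imath_R$ be its image in the linear dual of $\U^\imath$. This is the quantum symmetric subgroup of \cite[\S\S3.2, 3.5]{So25}, formed with our parameters. It is a quotient of $\RO_R(G)$ as a coalgebra and as a right module.

For $A=\widehat\U^\imath$ or $\widehat\U^\fk$, let $J$ be the kernel of the map to the small quantum group. Let $A^+\subset A[\hbar^{-1}]$ be the subalgebra generated by $A$ and $\hbar^{-1}J$. By Theorem~\ref{thm:iso}, the modules $M_\lambda$ are defined over $R[\hbar^{-1}]$. Put
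\[
\RO(A)=\Big\{f\in\bigoplus_{\lambda\in X^+}\End(M_\lambda)^*\ \Big|\ f(A^+)\subset R\Big\}.
\]
For $\widehat\U^\fk$, the algebra $A^+$ has the same image as the divided power form in the endomorphisms of any lattice. Hence $\RO(\widehat\U^\fk)=\RO_R(K)$.

\begin{thm}\label{thm:coalg}
We have $\RO(\widehat\U^\imath)=\RO^\imath_R$. Consequently $\RO^\imath_R\cong\RO_R(K)$ as $R$-coalgebras.
\end{thm}

\begin{proof}
The algebra $A^+$ preserves lattices, so $\RO^\imath_R\subset\RO(A)$. By Proposition~\ref{prop:generic}, this becomes an equality after inverting $\hbar$. It therefore suffices to show that an element of $\RO^\imath_\zeta$ vanishing on $A^+$ is zero.

The algebra $\RO_\zeta(G)$ is finite over its central subalgebra $\BC[G]$ of Frobenius pull-backs, and it surjects onto $\fu^*$ \cite{DCL}. So $\RO^\imath_\zeta$ is a coherent sheaf on $G$, and its fibre at $1$ surjects onto $(\fu^\imath)^*$.

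For every lattice, the entries of $u\mapsto ku-uk$ vanish on $\U^\imath$. Passing to the subquotients $V^\Fr$, we see that the entries of $g\mapsto\vartheta'g-g\vartheta'$ annihilate $\RO^\imath_\zeta$. They generate the ideal of $K$, so $\RO^\imath_\zeta$ is a sheaf on $K$. For $z\in\fm^\imath$, the operator $\tilde z/\hbar$ acts on this sheaf and lifts the corresponding invariant vector field on $K$. Hence the sheaf is locally free, say of rank $m$.

We claim that $m\leq\ell^{\dim K}$. Filter $\RO_R(G)$ and $\BC[G]$ by the height of the highest weights, and write $F_n$ for both filtrations. By Proposition~\ref{prop:generic}, the image of $F_n\RO_R(G)$ in $\RO^\imath_R$ has rank equal to the dimension $d_n$ of the image of $F_n\BC[G]$ in $\BC[K]$. Frobenius pull-back sends $F_n\BC[G]$ into $F_{\ell n}\RO_\zeta(G)$. Choose $m$ sections independent over $\BC[K]$, all coming from some $F_{n_0}$. Then
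\[
m\,d_n\leq d_{\ell n+n_0}\qquad\text{for all }n .
\]
Since $d_n=O(n^{\dim K})$, iterating this inequality proves the claim.

So the fibre at $1$ is $(\fu^\imath)^*$. If a section vanishes on $A^+$, then all its derivatives vanish in this fibre. Since $K$ is connected, the section is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
By Theorem~\ref{thm:coalg}, the finite-dimensional $\RO^\imath_\zeta$-comodules are the finite-dimensional type 1 modules over Lusztig's quantum group of $K$ at $\zeta$. The equivalence preserves underlying vector spaces. It lifts to $R$, where it matches the modules $M_\lambda$. Thus the Weyl module of highest weight $\lambda$ corresponds to the reduction of a lattice in $M_\lambda$.

Part (1) is now the highest weight theory of Lusztig's quantum group. Part (2) is the character formula of \cite{KL,KT}, which holds for all $\ell$ satisfying \eqref{eq:ell} by \cite{ABG}. Here lengths and Kazhdan--Lusztig polynomials refer to the walls of the antidominant alcove. Parts (3) and (4) follow from Theorem~\ref{thm:iso}, together with \cite{Lu90} and \cite{GK}. \qed

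\begin{remark}\label{rem:even}
Let $(G,K)=(\mathrm{SL}_2,\mathrm{SO}_2)$, so that $\U^\imath$ is generated by $F+q^{-1}EK_\alpha^{-1}$. On the three-dimensional module this element has eigenvalues $0$ and $\pm(q+q^{-1})$. At $q=\sqrt{-1}$ it is nilpotent and nonzero. So $\RO^\imath$ is not cosemisimple there, whereas $\RO(K)$ is. Theorem~\ref{thm:1} therefore fails for $\ell=4$.
\end{remark}

\end{document}
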